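# The range of the div–curl product

Claude

*Autonomous unpublished manuscript*

**Abstract.** We investigate which functions on $\mathbb R^n$, $n\ge3$, are the scalar product of a curl-free field in $L^p$ and a divergence-free field in $L^{p'}$. Coifman, Lions, Meyer and Semmes proved that such products lie in the Hardy space $\mathcal H^1$ and asked whether quantities of this kind exhaust it. We show that the answer is negative for every $p$ if $n=3$, and for every $p\ne n$ if $n\ge4$. In particular, this settles the case of square-integrable fields. For continuous data there is a threshold: every continuous function is locally a div–curl product if and only if $n\ge4$. More generally, a wedge product of $m\geq 2$ closed forms represents all continuous functions locally if and only if $m\le n-2$. The existence proof uses the scaling invariance of multiplier norms, as in the thin-film analysis of differential constraints by Kreisbeck and Rindler. We also give an application to heat transport.

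**MSC (2020):** 42B30 (primary); 35F50, 42B15, 49J45.

**Keywords:** compensated compactness, div–curl product, Hardy space, thin films, Fourier multipliers.

## 1. Introduction

Let $n\ge3$, $p\in(1,\infty)$ and $p'=p/(p-1)$. Given a scalar function $f$ on $\mathbb R^n$, we ask whether the system

$$E\cdot B=f,\qquad \operatorname{curl}E=0,\qquad \operatorname{div}B=0\tag{1.1}$$

has a solution with $E\in L^p$ and $B\in L^{p'}$. If $E$ is an electric field and $B$ a steady current, then $f$ is the power density. If $E$ is a temperature gradient and $B$ the velocity of an incompressible fluid, then (1.1) says that advection alone balances the heat source $f$.

The weak continuity of $E\cdot B$ is the div–curl lemma of Murat and Tartar [13, 17]. It was extended to wedge products by Robbin, Rogers and Temple [14]. Following Müller's work on nonnegative Jacobians [12], Coifman, Lions, Meyer and Semmes [2] proved that $E\cdot B\in\mathcal H^1(\mathbb R^n)$, and that every element of $\mathcal H^1$ is an infinite sum of div–curl products of $L^2$-fields. They asked whether compensated compactness quantities map onto $\mathcal H^1$, that is, whether one term suffices.

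Later work concentrated on the Jacobian. Iwaniec [6] conjectured the existence of a continuous right inverse, and Lindberg [9] excluded surjectivity on inhomogeneous Sobolev spaces. Hytönen [5] obtained series representations in Lebesgue spaces, while Guerra, Koch and Lindberg [4] showed that surjectivity is equivalent to an a priori estimate. Quadratic quantities are studied abstractly in [10].

The closest earlier result is the recent negative answer for the Jacobian in [18]. In the plane, Jacobians and div–curl products of $L^2$-fields are the same objects. For $n\ge3$, Jacobians correspond to $p=n$ and to the special fields $B$ that are cross products of $n-1$ gradients. An obstruction for Jacobians therefore does not decide (1.1), and to our knowledge this problem has remained open.

Our results are best stated for differential forms. Let $m\ge2$ and let $k_1,\dots,k_m$ be positive integers with sum $n$. We identify $n$-forms with functions. We call $f$ a *product of type $(k_1,\dots,k_m)$* in a bounded open set $\Omega$ if $f=\alpha_1\wedge\dots\wedge\alpha_m$ almost everywhere, where for some choice of exponents

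$$\alpha_i\in L^{p_i}(\Omega;\Lambda^{k_i}),\qquad \mathrm d\alpha_i=0,\qquad 1<p_i<\infty,\qquad \sum_{i=1}^m\frac1{p_i}=1.\tag{1.2}$$

No boundary conditions are imposed. Div–curl products are the products of type $(1,n-1)$.

**Theorem 1.1.** *Let $n\ge3$ and $2\le m\le n-1$.*

*(i) If $m=n-1$, there is a continuous function $f$ with zero integral and compact support in the unit ball that is not a product of type $(k_1,\dots,k_m)$ in any neighborhood of the origin.*

*(ii) Let $m\le n-2$. Put $\rho=\max_ik_i$ if this maximum is at least $3$, and $\rho=4$ otherwise. If $\rho/(\rho-1)<q<\rho$, then every $f\in L^q(\mathbb R^n)$ is a wedge product of closed forms of degrees $k_1,\dots,k_m$. All factors but one are constant of norm at most $\sqrt2$, and the remaining one has $L^q$-norm at most $c_{n,q}\|f\|_{L^q}$.*

The function in (i) is the same for all exponents, and the range in (ii) always contains $q=2$. For example, the div–curl product maps $L^\infty\times L^2$ onto $L^2$ if $n\ge4$, but not if $n=3$. Merging two factors shows that (i) also holds for $m=n$. That is the Jacobian case, for which we refer to [18] and claim no novelty.

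For the Hardy space we obtain the following.

**Theorem 1.2.** *Let $n\ge3$ and $1<p<\infty$, and suppose that $n=3$ or $p\ne n$. Then the functions $f$ for which (1.1) has a solution in $L^p(\mathbb R^n;\mathbb R^n)\times L^{p'}(\mathbb R^n;\mathbb R^n)$ form a meagre subset of $\mathcal H^1(\mathbb R^n)$. In particular, the div–curl product of $L^2$-fields is not onto $\mathcal H^1(\mathbb R^n)$ for any $n\ge3$.*

We do not decide the remaining case $p=n\ge4$. By Theorem 1.1(ii), no bounded function is a local counterexample there.

The method has parallels in dimension reduction. Kreisbeck and Rindler [8] study a differential constraint on a thin film through its anisotropically rescaled symbol. We recall two of their observations. First, waves that do not oscillate across the film retain the tangential constraint in the limit of symbols. Second, the remaining waves can be corrected by Fourier multipliers whose norms are unaffected by the rescaling.

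The first observation has an analogue in the proof of Theorem 1.1(i). For $n=3$ and $E=\nabla a$, our films are the layers between nearby level surfaces of $a$. A source inside such a layer must be carried away tangentially, and in two dimensions this has a logarithmically divergent cost. The layers are isolated by a chain rule, as in the renormalization of DiPerna and Lions [3]. We accumulate the cost by inserting a pattern at finer and finer scales, a device that goes back to Burago and Kleiner [1] and McMullen [11]; see also [16]. This is carried out in Section 3.

The second observation gives Theorem 1.1(ii) in Section 4, once it is combined with an average over rotations in the manner of Kaufman [7]. Section 5 treats the exponents $p\ne n$ by a separate, elementary argument, and Section 6 contains the application.

## 2. Preliminaries and technical tools

### 2.1. Notation

We write $Q=(0,1)^n$ and $Q_R=(-R,R)^n$, and $\mathbb B_r$ is the open ball of radius $r$ about the origin. Forms, matrices and tuples of them carry the Euclidean norm. Derivatives are distributional. The letter $c$ denotes constants that may vary between occurrences.

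We need three standard facts about $\mathcal H^1$. It embeds continuously into $L^1$. A bounded function $h$ with zero integral, supported in a ball of radius $r$, satisfies

$$\|h\|_{\mathcal H^1}\le c\,r^n\|h\|_\infty.\tag{2.1}$$

Finally, such functions are dense in $\mathcal H^1$.

### 2.2. Products of closed forms

In Sections 2 and 3 we set $k=n-2$. A tuple $\alpha=(\alpha_1,\dots,\alpha_{k+1})$ is *admissible* in a cube if it satisfies (1.2) there with degrees $(1,\dots,1,2)$. Then $\alpha_i=\mathrm da_i$ with $a_i\in W^{1,p_i}$ for $i\le k$, and we call $a=(a_1,\dots,a_k)$ a potential.

For a nonempty set $I\subset\{1,\dots,k+1\}$, let $\alpha_I$ be the wedge product of the $\alpha_i$, $i\in I$, in increasing order. Define

$$\Pi(\alpha)=\alpha_1\wedge\dots\wedge\alpha_k,\qquad P(\alpha)=\Pi(\alpha)\wedge\alpha_{k+1},\qquad U(\alpha)=(\alpha_I)_{1\le\#I\le k}.$$

For $n=3$ these are $\Pi=E$, $P=E\cdot B$ and $U=(E,B)$. We also put

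$$\omega_i(\alpha)=(-1)^{i-1}\alpha_{\{1,\dots,k+1\}\setminus\{i\}},\qquad 1\le i\le k.$$

Up to sign, $\Pi$ and the $\omega_i$ are components of $U$. They satisfy

$$\alpha_j\wedge\omega_i(\alpha)=\delta_{ij}P(\alpha),\qquad \alpha_j\wedge\Pi(\alpha)=0\qquad(1\le i,j\le k).\tag{2.2}$$

Mollification preserves closedness, and by Hölder's inequality products of the mollified factors converge in $L^1_{\rm loc}$. Hence every $\alpha_I$ is closed, and

$$\alpha_I=\mathrm d\bigl(a_i\,\alpha_{I\setminus\{i\}}\bigr)\qquad\text{if }\#I\ge2\text{ and }i=\min I.\tag{2.3}$$

**Lemma 2.1 (Chain rule).** *Let $\alpha$ be admissible with potential $a$. If $G\in C_c^\infty(\mathbb R^k;\mathbb R^k)$ and $\tau_1,\dots,\tau_k$ are constant $1$-forms, then*

$$\mathrm d\Bigl[\sum_{i=1}^kG_i(a)\bigl(\omega_i(\alpha)-\Pi(\alpha)\wedge\tau_i\bigr)\Bigr]=(\operatorname{div}G)(a)\,P(\alpha).$$

*Proof.* For smooth tuples this follows from (2.2). In general, mollify $a$ and $\alpha_{k+1}$. The products converge in $L^1_{\rm loc}$, and the compositions with $G$ and $\operatorname{div}G$ converge boundedly almost everywhere. Both sides therefore converge as distributions. ∎

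For $M\ge n$, let $\mathcal K_M$ be the set of tuples that are admissible in $Q$ with exponents $p_i\le M$ and norms $\|\alpha_i\|_{L^{p_i}}\le M$. Each component of $U$ omits at least one factor. Hölder's inequality thus gives a constant $\Lambda_M\geq 1$ with

$$\|U(\alpha)\|_{L^{M'}(Q)}\le\Lambda_M\qquad\text{for all }\alpha\in\mathcal K_M.\tag{2.4}$$

The next lemma is the usual weak continuity of wedge products [14]. We include the proof because the exponents may vary along the sequence.

**Lemma 2.2 (Compactness).** *Every sequence $(\alpha^j)\subset\mathcal K_M$ has a subsequence such that, for some $\alpha\in\mathcal K_M$,*

$$U(\alpha^j)\rightharpoonup U(\alpha)\ \text{ in }L^{M'}(Q),\qquad P(\alpha^j)\to P(\alpha)\ \text{ in distributions}.$$

*Proof.* We may assume that $p_i^j\to p_i$ and that $\alpha_i^j\rightharpoonup\alpha_i$ in $L^{M'}$. For $1\le q<p_i$ we have $\|\alpha^j_i\|_{L^q}\le M$ for large $j$. Thus $\|\alpha_i\|_{L^q}\le M$, and letting $q\uparrow p_i$ shows that $\alpha\in\mathcal K_M$.

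We prove $\alpha_I^j\to\alpha_I$ in distributions by induction on $\#I$. Let $\#I\ge2$ and $i=\min I$, and normalize the potentials to have mean zero. By Rellich's theorem, $a_i^j\to a_i$ in $L^s$ for some finite $s>p_i$. Since $s'<p_i'$, the forms $\alpha^j_{I\setminus\{i\}}$ are bounded in $L^{s'}$ for large $j$. By the induction hypothesis they converge weakly in this space to $\alpha_{I\setminus\{i\}}$. We can therefore pass to the limit in (2.3). Together with (2.4), this proves the lemma. ∎

### 2.3. Integrands of linear growth

On any Euclidean space, set

$$W(z)=\sqrt{1+|z|^2},\qquad V(z)=\min\{|z|,|z|^2\}.$$

The function $V$ is $2$-Lipschitz and increasing in $|z|$, and $V(tz)\le t^2V(z)$ for $t\ge1$. For each $L\ge1$ there is $c_L\in(0,1]$ such that

$$W(z)\ge W(z_0)+DW(z_0)\cdot(z-z_0)+c_LV(z-z_0)\qquad\text{if }|z_0|\le L.\tag{2.5}$$

For $|z-z_0|\le1$ this holds because $D^2W$ is positive definite, and it extends to all $z$ by convexity along rays. Splitting the domain according to whether $|z|>1$ gives

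$$\int|z||\varphi|\,dx\le K\|\varphi\|_{L^\infty}+K^{1/2}\|\varphi\|_{L^2}\qquad\text{if }\int V(z)\,dx\le K.\tag{2.6}$$

**Lemma 2.3.** *For every $K>0$ there is $\lambda\ge1$ with the following property. If $C\subset\mathbb R^n$ is a cube of any size and $v\in W^{1,1}(C;\mathbb R^k)$ satisfies $\int_CV(Dv)\,dx\le K$, then for some $b\in\mathbb R^k$,*

$$|\{x\in C:|v(x)-b|>\lambda\}|\le\frac1{6n}.$$

*Proof.* Let $b_i$ be a median of $v_i$, and let $w$ be one of the $2k$ functions $\pm(v_i-b_i)$. For $t>0$ put

$$z=\min\{w_+/t,1\},\qquad X=\int_Cz^{2n/(n-2)}\,dx.$$

Since $z$ vanishes on at least half of $C$, the scale-invariant Sobolev–Poincaré inequality in $W^{1,1}$ applies to $z^{2(n-1)/(n-2)}$. With (2.6) it yields

$$X^{(n-1)/n}\le\frac ct\int_Cz^{n/(n-2)}|Dv|\,dx\le\frac ct\bigl(K+K^{1/2}X^{1/2}\bigr),$$

where $c$ depends only on $n$. Consequently,

$$|\{w\ge t\}|\le X\le c\,(K/t)^{n/(n-1)}+c\,(K/t^2)^{n/(n-2)}.$$

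Choose $t\ge1$ so that the right-hand side is at most $1/(12nk)$, and set $\lambda=t\sqrt k$. ∎

## 3. Proof of non-existence

We first bound the source that a two-dimensional film can carry away. This yields a pattern of fixed volume whose insertion into the zero set of $f$ costs as much energy as we wish. Repeated insertion then rules out any uniform bound on the factors.

### 3.1. Sources in a thin film

**Lemma 3.1.** *Let $K,H\ge1$ and $R\ge6H$. Let $T\subset\mathbb R^n$ be a two-dimensional linear subspace, let $S=\{x:\operatorname{dist}(x,T)\le H\}$, and let $N$ be a set with $|N|\le1$. Suppose that an $(n-1)$-form $\Xi$ on $Q_R$ satisfies*

$$\int_{Q_R}V(\Xi)\,dx\le K,\qquad \Xi=0\ \text{ outside }S\cup N,\qquad \mathrm d\Xi=h,$$

*where $h\in L^1(Q_R)$ vanishes outside $\mathbb B_H$. Then*

$$\Bigl|\int h\,dx\Bigr|\le c_{n,K,H}\Bigl(\log\frac R{2H}\Bigr)^{-1/2}.$$

*Proof.* Write $x=x'+x''\in T\oplus T^\perp$ and put $\sigma=1/\log(R/(2H))\le1$. Define

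$$\eta(t)=\min\Bigl\{1,\ \sigma\log_+\frac R{2t}\Bigr\},\qquad\varphi(x)=\eta(|x'|)\,\eta(|x''|).$$

The function $\varphi$ is Lipschitz, has compact support in $Q_R$ and equals $1$ on $\mathbb B_H$. Moreover, $|\nabla\varphi|\le2\sigma$. On $S$ it depends only on $x'$, so

$$\int_{S\cup N}|\nabla\varphi|^2\,dx\le(2H)^k\,2\pi\sigma^2\int_H^{R/2}\frac{dt}t+4\sigma^2=2\pi(2H)^k\sigma+4\sigma^2.$$

Since $\int h\,dx=-\int\mathrm d\varphi\wedge\Xi$, the claim follows from (2.6), applied on $Q_R\cap(S\cup N)$. ∎

**Remark 3.2.** For $n=3$, shrinking $Q_R$ to unit size turns $S$ into a film of thickness $\varepsilon=H/R$. The rescaled divergence has symbol $(\xi',\xi_3/\varepsilon)$, and on $\{\xi_3=0\}$ the tangential constraint survives as $\varepsilon\to0$; see [8, Section 4]. In [8] these waves are corrected by a field that crosses the faces of the film. Here $\Xi$ vanishes beyond the faces, apart from the set $N$, so no such correction is available. The function $\varphi$ tests exactly these waves.

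### 3.2. The cost of one cell

For an integer $\ell\ge1$ define

$$\psi_\ell=\mathbf 1_Q-\frac1n\sum_{i=1}^n\mathbf 1_{Q+\ell\mathbf e_i}.$$

Then $|\psi_\ell|\le1$ and $\int\psi_\ell\,dx=0$. The set $\{\psi_\ell\ne0\}$ has measure $n+1$, independently of $\ell$.

For $L\ge1$, let $\mathcal G_L$ be the set of constant tuples $\alpha^0$ with

$$P(\alpha^0)=0,\qquad|U(\alpha^0)|\le L,\qquad|\Pi(\alpha^0)|\ge1/L.$$

**Proposition 3.3.** *For all $K,L\ge1$ there are integers $R>\ell\ge1$ such that*

$$\int_{Q_R}V\bigl(U(\alpha)-U(\alpha^0)\bigr)\,dx>K$$

*whenever $\alpha^0\in\mathcal G_L$ and $\alpha$ is admissible in $Q_R$ with $P(\alpha)=\psi_\ell$.*

*Proof.* Suppose that the integral is at most $K$. All parameters chosen below depend only on $n$, $K$ and $L$.

*Step 1: The potential is close to a linear map.* Let $A\in\mathbb R^{k\times n}$ have rows $\alpha_1^0,\dots,\alpha^0_k$. Its singular values are at most $L$, and their product is $|\Pi(\alpha^0)|\ge1/L$. Hence $T=\ker A$ is two-dimensional, and

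$$|Ax|\ge L^{-k}\operatorname{dist}(x,T).\tag{3.1}$$

Also, $|A\mathbf e_{i_0}|\ge L^{-k}/\sqrt n$ for some index $i_0$. By Lemma 2.3 we can choose the potential $a$ so that

$$|a(x)-Ax|\le\lambda\quad\text{on }Q_R\setminus N,\qquad\text{where }|N|\le\frac1{6n}.\tag{3.2}$$

Here $\lambda$ is independent of $\ell$ and $R$.

*Step 2: A layer with a net source.* Put $\lambda_1=\lambda+L\sqrt n$ and fix an integer $\ell\ge3\sqrt n\,L^k\lambda_1$. By (3.2),

$$|a|\le\lambda_1\ \text{ on }Q\setminus N,\qquad 2\lambda_1\le|a|\le\lambda_1+\ell L\ \text{ on }(Q+\ell\mathbf e_{i_0})\setminus N.$$

Choose a radial function $g\in C_c^\infty(\mathbb R^k)$ with $|g|\le1$ and $\int g\,dy=0$ such that

$$g(y)=1\ \text{ for }|y|\le\lambda_1,\qquad g(y)=0\ \text{ for }2\lambda_1\le|y|\le\lambda_1+\ell L.$$

Estimating the contributions of $Q$, of $Q+\ell\mathbf e_{i_0}$ and of the other $n-1$ cubes, we find

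$$\int g(a)\psi_\ell\,dx\ge(1-2|N|)-\frac{|N|}n-\frac{n-1}n\ge\frac1n-3|N|\ge\frac1{2n}.\tag{3.3}$$

The field $G(y)=y\int_0^1g(ty)\,t^{k-1}dt$ is smooth and satisfies $\operatorname{div}G=g$. Since $g$ is radial with zero integral, $G$ vanishes outside some ball $\{|y|\le\lambda_2\}$.

*Step 3: The flux in the layer.* By (2.2) and $P(\alpha^0)=0$, the wedge product of $\omega_i(\alpha^0)$ with each of the independent $1$-forms $\alpha_1^0,\dots,\alpha_k^0$ vanishes. Expand $\omega_i(\alpha^0)$ in an orthonormal basis whose first $k$ elements span the same space as these forms. Every nonzero term must contain all of those $k$ elements. Thus

$$\omega_i(\alpha^0)=\Pi(\alpha^0)\wedge\tau_i$$

for a constant $1$-form $\tau_i$ with $|\tau_i|=|\omega_i(\alpha^0)|/|\Pi(\alpha^0)|\le L^2$. Set

$$\Xi=\sum_{i=1}^kG_i(a)\bigl(\omega_i(\alpha)-\Pi(\alpha)\wedge\tau_i\bigr).$$

By Lemma 2.1, $\mathrm d\Xi=g(a)\psi_\ell$. Each bracket is linear in $U(\alpha)$ and vanishes at $U(\alpha^0)$. Hence $|\Xi|\le c_1|U(\alpha)-U(\alpha^0)|$ with $c_1=c_1(n,K,L)\ge1$, and so $\int_{Q_R} V(\Xi)\,dx\le c_1^2K$.

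*Step 4: Conclusion.* Let $H=L^k(\lambda+\lambda_2)+\ell+\sqrt n$. By (3.1) and (3.2), $\Xi$ vanishes outside $\{\operatorname{dist}(\cdot,T)\le H\}\cup N$. Moreover, $\psi_\ell$ vanishes outside $\mathbb B_H$. If $R$ is large enough in terms of $n$, $K$ and $L$, Lemma 3.1 contradicts (3.3). ∎

### 3.3. Non-degeneracy on the zero set

Proposition 3.3 is useful only where $f$ vanishes but $\Pi$ does not. A source with nonzero integral forces such points to exist. Let $Q_*=(\frac13,\frac23)^n$ and $f_0=\mathbf 1_{Q_*}$.

**Lemma 3.4.** *For every $M\ge n$ there is $L\ge1$ with the following property. If $\alpha\in\mathcal K_M$ satisfies $|P(\alpha)|\le1$ and $|\{P(\alpha)\ne f_0\}|\le1/L$, then*

$$|\{x\in Q:\alpha(x)\in\mathcal G_L\}|\ge1/L.$$

*Proof.* Otherwise there is a counterexample $\alpha^j$ for each $L=j\in\mathbb N$. Then $P(\alpha^j)\to f_0$ in $L^1(Q)$. The set $\{x\in Q\setminus Q_*:|\Pi(\alpha^j)|\ge1/j\}$ is contained in

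$$\{\alpha^j\in\mathcal G_j\}\cup\{P(\alpha^j)\ne f_0\}\cup\{|U(\alpha^j)|>j\},$$

which has measure at most $(2+\Lambda_M)/j$. Hence $\Pi(\alpha^j)\to0$ in measure on $Q\setminus Q_*$. Lemma 2.2 now gives $\alpha\in\mathcal K_M$ with $P(\alpha)=f_0$ and $\Pi(\alpha)=0$ almost everywhere outside $Q_*$.

Let $\Pi_\varepsilon$ and $\beta_\varepsilon$ be mollifications of $\Pi(\alpha)$ and $\alpha_{k+1}$. For small $\varepsilon$, the form $\Pi_\varepsilon$ is closed and compactly supported in $(\frac14,\frac34)^n$, and $\beta_\varepsilon$ is exact on this cube. Stokes' theorem gives $\int\Pi_\varepsilon\wedge\beta_\varepsilon=0$. Letting $\varepsilon\to0$ yields $\int f_0\,dx=0$, which is false. ∎

### 3.4. Iteration

**Proposition 3.5.** *For every $M\ge n$ there is $h\in C_c^\infty(Q)$ with $|h|\le1$ and $h\notin P(\mathcal K_M)$.*

*Proof.* Suppose not. By Lemma 2.2 the set $P(\mathcal K_M)$ is closed in $L^1(Q)$, so it contains every measurable $f$ with $|f|\le1$. For such $f$ define

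$$\mathcal E(f)=\inf\Bigl\{\int_QW(U(\alpha))\,dx:\ \alpha\in\mathcal K_M,\ P(\alpha)=f\Bigr\}.$$

By (2.4),

$$1\le\mathcal E(f)\le1+\Lambda_M.\tag{3.4}$$

Take $L$ from Lemma 3.4 and set $K=8(n+1)L^2\Lambda_M/c_L$. Let $\ell$ and $R$ be given by Proposition 3.3, and put $\delta=(2R)^{-n}$.

*Step 1: Inserting the pattern.* Call $f$ a step function if, for some $j_0\in\mathbb N$, it is constant on each open cube of the grid $j_0^{-1}\mathbb Z^n$. Let $f$ be a step function with

$$|f|\le1,\qquad|\{f\ne f_0\}|\le1/L.\tag{3.5}$$

Let $j$ run through the multiples of $j_0$. On each cube of the grid $j^{-1}\mathbb Z^n$ on which $f=0$, replace $f$ by $\psi_\ell(2Rj(x-\bar x))$, where $\bar x$ is the center of the cube. Call the result $f_j$. It is a step function, and

$$|f_j|\le1,\qquad|\{f_j\ne f\}|\le(n+1)\delta.\tag{3.6}$$

Since $\int\psi_\ell\,dx=0$, we have $f_j\to f$ in distributions. We claim that

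$$\liminf_{j\to\infty}\mathcal E(f_j)\ge\mathcal E(f)+\frac{c_LK\delta}{2L}.\tag{3.7}$$

*Step 2: Localization.* Pass to a subsequence realizing the lower limit. Choose $\alpha^j\in\mathcal K_M$ with $P(\alpha^j)=f_j$ and energy at most $\mathcal E(f_j)+1/j$. By Lemma 2.2 we may assume that

$$U^j:=U(\alpha^j)\rightharpoonup U:=U(\alpha),\qquad\text{where }\alpha\in\mathcal K_M\text{ and }P(\alpha)=f.$$

Lemma 3.4 and Lusin's theorem give a compact set $F\subset\{f=0\}$ with $|F|\ge1/(2L)$ such that $\alpha|_F$ is continuous and takes values in $\mathcal G_L$. We may assume that $F$ avoids the faces of all the grids, since these form a null set.

Let $F_j\supset F$ be the union of the open grid cubes $C$ of side $1/j$ that meet $F$. Each such cube carries a copy of $\psi_\ell$. Choose $x_C\in C\cap F$ and set $\bar U^j=U(x_C)$ on $C$. Composing the coefficients of $\alpha^j$ with a translation and a dilation preserves admissibility. Proposition 3.3 therefore gives $\int_CV(U^j-\bar U^j)\,dx\ge K\delta|C|$, and summation yields

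$$\int_{F_j}V(U^j-\bar U^j)\,dx\ge K\delta|F|.$$

Since $F$ is compact, $|F_j\setminus F|\to0$. By (2.4) and $|\bar U^j|\le L$, the contribution of $F_j\setminus F$ tends to zero. On $F$ we have $\bar U^j\to U$ uniformly, and $V$ is Lipschitz. Thus

$$\liminf_{j\to\infty}\int_FV(U^j-U)\,dx\ge\frac{K\delta}{2L}.$$

*Step 3: The gain in energy.* Using (2.5) on $F$ and the convexity of $W$ elsewhere, we obtain

$$\int_QW(U^j)\,dx\ge\int_QW(U)\,dx+\int_QDW(U)\cdot(U^j-U)\,dx+c_L\int_FV(U^j-U)\,dx.$$

The first term on the right is at least $\mathcal E(f)$. The second tends to zero because $DW$ is bounded. This proves (3.7).

*Step 4: Repetition.* For a suitable $j$, replacing $f$ by $f_j$ raises $\mathcal E$ by at least $c_LK\delta/(4L)$. Start from $f_0$ and repeat this replacement as long as (3.5) holds. By (3.6), it can be performed at least $1/((n+1)L\delta)$ times. The total increase is then at least

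$$\frac{c_LK}{4(n+1)L^2}=2\Lambda_M,$$

which contradicts (3.4). ∎

*Proof of Theorem 1.1(i).* Since $m=n-1$, the degrees are $(1,\dots,1,2)$ up to order. For $j\ge n$, let $h_j$ be given by Proposition 3.5 with $M_j=j^22^{jn}$, extended by zero. With $\mathbf e=(1,\dots,1)$, define

$$f(x)=\sum_{j\ge n}\frac1j\,h_j(2^jx-\mathbf e)+\zeta(x),$$

where $\zeta\in C_c^\infty(\mathbb B_1\setminus\overline{\mathbb B}_{1/2})$ is chosen so that $\int f\,dx=0$. The terms of the series are supported in the disjoint cubes $2^{-j}(\mathbf e+Q)\subset\mathbb B_{1/2}$ and tend to zero uniformly. Hence $f$ is continuous.

Suppose that $f=P(\alpha)$ for a tuple that is admissible in a cube about the origin. For large $j$, the forms $\tilde\alpha_i(y)=\alpha_i(2^{-j}(\mathbf e+y))$ are defined on $Q$ and satisfy $\|\tilde\alpha_i\|_{L^{p_i}}\le2^{jn}\|\alpha_i\|_{L^{p_i}}$. The tuple $(j\tilde\alpha_1,\tilde\alpha_2,\dots,\tilde\alpha_{k+1})$ has product $h_j$, and it belongs to $\mathcal K_{M_j}$ once $j$ is large enough. This contradicts the choice of $h_j$. ∎

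## 4. Proof of existence

We fix all factors but one and solve for the last in Fourier space. The resulting symbol is unbounded near a subspace. We split it into anisotropic dilates of a single multiplier and use, as in [8, Section 2], that these dilations preserve multiplier norms. Below, $T_\mu$ is the operator with symbol $\mu$, and $dO$ is the Haar probability measure on $SO(n)$.

*Proof of Theorem 1.1(ii).* Reordering the factors changes only a sign, so we may assume that $k_1\le\dots\le k_m$.

*Step 1: The symbol.* We choose constant forms $\alpha_1,\dots,\alpha_{m-1}$ and denote their product by $\omega$. If $k_m\ge3$, we take products of coordinate differentials such that $\omega=\mathrm dx_{\rho+1}\wedge\dots\wedge\mathrm dx_n$. Otherwise $k_{m-1}=k_m=2$, because $\sum_i(k_i-1)=n-m\ge2$. In this case we arrange that

$$\omega=\mathrm dx_5\wedge\dots\wedge\mathrm dx_n\wedge(\mathrm dx_1\wedge\mathrm dx_2+\mathrm dx_3\wedge\mathrm dx_4).$$

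Write $\xi=(\xi',\xi'')\in\mathbb R^\rho\times\mathbb R^{n-\rho}$ and regard $\xi$ as a $1$-form. In both cases $\omega\wedge\xi=\omega\wedge\xi'$ has norm $|\xi'|$. With $*$ the Hodge star, define the real and even symbol

$$\mathfrak m(\xi)=\frac{\xi\wedge*(\omega\wedge\xi)}{|\omega\wedge\xi|^2}\in\Lambda^{k_m}.\tag{4.1}$$

It satisfies

$$\xi\wedge\mathfrak m(\xi)=0,\qquad\omega\wedge\mathfrak m(\xi)=1\qquad\text{for }\xi'\ne0.\tag{4.2}$$

*Step 2: Anisotropic decomposition.* The components of $\mathfrak m$ are linear combinations of the symbols $\xi'_r\xi'_s/|\xi'|^2$ and $\xi''_r\xi'_s/|\xi'|^2$. Those of the first kind give products of Riesz transforms in $x'$, which are bounded on $L^q$. Let $\mu$ be one of the second kind.

Choose $\vartheta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\vartheta(2^jt)=1$ for $t>0$, and set

$$\mu_0(\xi)=\mu(\xi)\,\vartheta(|\xi'|/|\xi''|),\qquad\mu_j(\xi)=\mu_0(2^j\xi',\xi'').$$

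Then $\mu=\sum_{j\in\mathbb Z}2^j\mu_j$ almost everywhere. The symbol $\mu_0$ is $0$-homogeneous and smooth away from the origin. By Mihlin's theorem, $T_{\mu_0}$ is bounded on $L^s$ for $1<s<\infty$. Each $T_{\mu_j}$ is conjugate to $T_{\mu_0}$ by a linear change of variables, and so has the same norm.

*Step 3: Averaging over rotations.* Define

$$S_jf(O,x)=T_{\mu_j}(f\circ O)(x),\qquad(O,x)\in SO(n)\times\mathbb R^n.$$

By Step 2, $\|S_j\|_{L^s\to L^s}\le c_s$ for all $j\in\mathbb Z$ and $1<s<\infty$.

For $j\ge1$, the symbol $\mu_j$ is supported in the cone $\{|\xi'|\le2^{1-j}|\xi|\}$. This cone meets the unit sphere in a set of measure at most $c2^{-j\rho}$. Plancherel's and Fubini's theorems give

$$\|S_jf\|_{L^2}^2=\int|\hat f(\xi)|^2\int_{SO(n)}|\mu_j(O^{-1}\xi)|^2\,dO\,d\xi\le c\,2^{-j\rho}\|f\|_{L^2}^2.$$

We interpolate by the Riesz–Thorin theorem, taking $s$ close to $1$ or to $\infty$. This yields

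$$\|S_j\|_{L^q\to L^q}\le c_{q,\theta}\,2^{-j\theta}\qquad\text{for }j\ge1\text{ and every }\theta<\rho/\max\{q,q'\}.$$

Our assumption on $q$ permits $\theta>1$. Hence $\sum_{j\in\mathbb Z}2^jS_j$ converges in operator norm, both for the exponent $q$ and for the exponent $2$.

*Step 4: Conclusion.* Collecting the components, we obtain a bounded operator

$$S:L^q(\mathbb R^n)\to L^q(SO(n)\times\mathbb R^n;\Lambda^{k_m}).$$

If $f$ is a Schwartz function, then $\beta_O:=Sf(O,\cdot)$ equals $T_{\mathfrak m}(f\circ O)$ for almost every $O$. By (4.2),

$$\mathrm d\beta_O=0,\qquad\omega\wedge\beta_O=f\circ O\qquad\text{for almost every }O.$$

These identities extend to all $f\in L^q$. Indeed, approximate $f$ by Schwartz functions and pass to a subsequence along which the forms $\beta_O$ converge in $L^q(\mathbb R^n)$ for almost every $O$.

By Fubini's theorem there is an $O$ for which the identities hold and $\|\beta_O\|_{L^q}\le c\|f\|_{L^q}$. Pulling all factors back by $O^{-1}$ completes the proof. ∎

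For $m=n-1$ the same construction has $\rho=2$, and it fails by only a logarithm. In particular, the next result shows that the function in Theorem 1.1(i) cannot be Hölder continuous.

**Proposition 4.1.** *Let $f\in L^2_{\rm loc}(\mathbb R^n)$ be $\mathbb Z^n$-periodic with $\sum_{\xi\in\mathbb Z^n}|\hat f(\xi)|^2\log(2+|\xi|)<\infty$. Then $f$ is the wedge product of $n-2$ constant $1$-forms and a closed periodic $2$-form in $L^2_{\rm loc}$.*

*Proof.* Let $\omega_O=O^*(\mathrm dx_3\wedge\dots\wedge\mathrm dx_n)$, and let $\mathfrak m_O$ be the corresponding symbol (4.1). For $\xi\ne0$ put $X_\xi(O)=|\omega_O\wedge\xi|^2/|\xi|^2$, so that $|\mathfrak m_O(\xi)|^2\le1/X_\xi(O)$.

The variable $X_\xi$ is the squared length of the projection of a uniformly distributed unit vector onto a plane. Hence $\{X_\xi<t\}$ has measure at most $ct$. For small $\kappa>0$, the set

$$\mathcal O=\{O:X_\xi(O)\ge\kappa|\xi|^{-n-1}\text{ for all }\xi\in\mathbb Z^n\setminus\{0\}\}$$

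therefore has measure at least $\frac12$, and $\int_{\mathcal O}X_\xi^{-1}dO\le c\log(2+|\xi|)$. It follows that $\sum_{\xi\ne0}|\mathfrak m_O(\xi)\hat f(\xi)|^2<\infty$ for some $O\in\mathcal O$.

Define $\beta$ by $\hat\beta(\xi)=\mathfrak m_O(\xi)\hat f(\xi)$ for $\xi\ne0$ and $\hat\beta(0)=\hat f(0)\,{*\omega_O}$. Then $\mathrm d\beta=0$ and $\omega_O\wedge\beta=f$. ∎

## 5. A sign condition implies decay

Nonnegative div–curl products belong locally to $L\log L$ by [2]. For $p\ne n$, truncating the potential gives a further restriction, which Hardy space functions need not obey.

**Proposition 5.1.** *Let $1<p<\infty$ with $p\ne n$. Suppose that $E\in L^p$ and $B\in L^{p'}$ solve (1.1) in $\mathbb B_2$ with $f\ge0$. Then, for $0<r\le\frac12$,*

$$\int_{\mathbb B_r}f\,dx\le c_{n,p}\,r^\gamma\,\|E\|_{L^p(\mathbb B_2)}\|B\|_{L^{p'}(\mathbb B_2)},\qquad\gamma=\frac{|n-p|}{\max\{n,p\}}.$$

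*Proof.* Normalize both norms to $1$ and write $E=\nabla a$. Let $a_t=\max\{-t,\min\{a,t\}\}$. Then

$$\operatorname{div}(a_tB)=\mathbf 1_{\{|a|<t\}}f,\qquad\operatorname{div}\bigl((a-a_t)B\bigr)=\mathbf 1_{\{|a|\ge t\}}f,\tag{5.1}$$

and both right-hand sides are nonnegative. For $s\le1$, let $\chi_s\in C_c^\infty(\mathbb B_{2s};[0,1])$ equal $1$ on $\mathbb B_s$, with $|\nabla\chi_s|\le c/s$.

If $p>n$, normalize $a(0)=0$. By Morrey's inequality, $|a|<t:=cr^{1-n/p}$ on $\mathbb B_r$. Testing the first identity in (5.1) with $\chi_1$ gives $\int_{\mathbb B_r}f\,dx\le ct$, as required.

If $p<n$, normalize $a$ to have mean zero. Then $\|a\|_{L^{np/(n-p)}}\le c$ by the Sobolev–Poincaré inequality, and hence $\|a-a_t\|_{L^p}\le ct^{-p/(n-p)}$. Test the first identity with $\chi_r$ and the second with $\chi_1$ to obtain

$$\int_{\mathbb B_r}f\,dx\le c\,t\,r^{(n-p)/p}+c\,t^{-p/(n-p)}.$$

For $t=r^{-(n-p)^2/(np)}$, both terms equal $c\,r^{(n-p)/n}$. ∎

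*Proof of Theorem 1.2.* We first find $f_*\in\mathcal H^1$, supported in $\mathbb B_1$, such that (1.1) has no solution in $L^p\times L^{p'}$ in any neighborhood of the origin. For $n=3$, take the function from Theorem 1.1(i).

For $p\ne n$, let $\phi_j=|\mathbb B_{2^{-j}}|^{-1}\mathbf 1_{\mathbb B_{2^{-j}}}$ and set

$$f_*=\sum_{j\ge1}\frac{\phi_{j+1}-\phi_j}{j^2}=-\phi_1+\sum_{j\ge2}\Bigl(\frac1{(j-1)^2}-\frac1{j^2}\Bigr)\phi_j.$$

The first series converges in $\mathcal H^1$ by (2.1). The second expression shows that $f_*\ge0$ near the origin and that

$$\int_{\mathbb B_{2^{-j}}}f_*\,dx\ge(j-1)^{-2}-2^{-(j-1)n}\qquad\text{for }j\ge2.$$

This decay is slower than any power of the radius. After rescaling, Proposition 5.1 excludes a solution near the origin.

Now let $\mathcal R_M$ be the set of div–curl products on $\mathbb R^n$ with $\|E\|_{L^p},\|B\|_{L^{p'}}\le M$. It is closed in $\mathcal H^1$ by weak compactness and the div–curl lemma. It remains to show that its complement is dense.

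Let $h$ be bounded and compactly supported, with zero integral. Set $h$ to zero on $\mathbb B_r$, and restore the zero integral by adding a constant on $\mathbb B_{2r}\setminus\mathbb B_r$. Then add $f_*(\cdot/r)$. By (2.1) and scaling, these changes have $\mathcal H^1$-norm $O(r^n)$. The resulting function equals $f_*(\cdot/r)$ near the origin, so it lies in no $\mathcal R_M$. Hence each $\mathcal R_M$ is nowhere dense, and $\bigcup_{M\in\mathbb N}\mathcal R_M$ is meagre. ∎

## 6. Application: Heat transport by incompressible flows

Let $\Omega\subset\mathbb R^n$ be a bounded domain containing the origin. A steady flow $u\in L^2(\Omega;\mathbb R^n)$ and a temperature $\Theta\in W^{1,2}(\Omega)$ with heat source $f$ satisfy

$$u\cdot\nabla\Theta-\Delta\Theta=f,\qquad\operatorname{div}u=0.\tag{6.1}$$

Let $\mathcal D_f(\mathrm{Pe})$ be the infimum of the thermal dissipation $\|\nabla\Theta\|_{L^2}^2$ over all distributional solutions with $\|u\|_{L^2}\le\mathrm{Pe}$. We impose no boundary conditions; imposing any can only increase this infimum.

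For balanced sources and sinks, Song, Fantuzzi and Tobasco [15] obtained lower bounds of order $\mathrm{Pe}^{-2}$ on the dissipation and related their sharpness to the pure advection equation. In three dimensions this rate need not be attainable, even for a continuous source.

**Corollary 6.1.** *If $n=3$ and $f$ is the function from Theorem 1.1(i), then*

$$\mathrm{Pe}^2\,\mathcal D_f(\mathrm{Pe})\to\infty\qquad\text{as }\mathrm{Pe}\to\infty.$$

*If $n\ge4$, then $\mathrm{Pe}^2\,\mathcal D_f(\mathrm{Pe})\le c_n|\Omega|\,\|f\|_{L^2}^2$ for all $f\in L^2(\Omega)$ and $\mathrm{Pe}>0$.*

*Proof.* If the first claim fails, there are $\mathrm{Pe}_j\to\infty$ and solutions $(u_j,\Theta_j)$ of (6.1) such that $E_j=\mathrm{Pe}_j\nabla\Theta_j$ and $B_j=u_j/\mathrm{Pe}_j$ are bounded in $L^2$. Then

$$E_j\cdot B_j=f+\mathrm{Pe}_j^{-1}\operatorname{div}E_j\to f$$

in distributions. By the div–curl lemma, the weak limits of a subsequence solve (1.1) in $\Omega$. This contradicts Theorem 1.1(i).

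For the second claim, assume $f\ne0$ and extend it by zero. Theorem 1.1(ii) with $q=2$ gives $f=E\cdot B$ with $E$ constant, $|E|\le\sqrt2$ and $b:=\|B\|_{L^2}\le c_n\|f\|_{L^2}$. The pair $u=(\mathrm{Pe}/b)B$, $\Theta=(b/\mathrm{Pe})\,E\cdot x$ solves (6.1) and gives the stated bound. ∎
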